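\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{corB}{Corollary B}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cT{\mathcal T}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\title{Self-joinings of area preserving flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
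Consider a smooth area-preserving flow on a closed orientable surface whose set of fixed points is finite and non-empty and whose saddles are non-degenerate. We prove that each ergodic component of the area on a quasi-minimal component is a finite extension of a flow with minimal self-joinings. No Diophantine, genericity or asymmetry condition is imposed. In particular, every such flow has finitely many factors and has finite index in its centralizer, and two such flows are disjoint unless they are finite extensions of a common factor.
\end{abstract}
\tableofcontents

\section{Introduction}

The non-periodic dynamics of an area-preserving flow on a closed orientable surface takes place on finitely many quasi-minimal components. On each of them the flow is a special flow over an interval exchange transformation (IET), and non-degenerate saddles produce logarithmic singularities of the roof function. Most of the ergodic theory of these flows concerns almost every IET. For asymmetric singularities the typical flow is mixing, by work of Sinai and Khanin, \cite{SK}, Ulcigrai, \cite{U1}, and Ravotti, \cite{Rav}. For symmetric singularities it is weakly mixing but not mixing, \cite{U2,U3}. In both cases there are exceptional flows with the opposite mixing behavior, \cite{FKZ,CW}.

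The factors of a flow, its centralizer and the systems from which it is disjoint are governed by its joinings. The model result is Ratner's classification of joinings of horocycle flows, \cite{Rat}. The most rigid possibility is that of \emph{minimal self-joinings} (MSJ), \cite{Rud}: every ergodic self-joining of any order is a product of off-diagonal measures, that is, of laws of tuples $(\phi_{t_1}x,\dots,\phi_{t_n}x)$.

Fr\k{a}czek and Lema\'nczyk, \cite{FL2}, carried Ratner's shearing method over to special flows. A variant of it shows that non-product ergodic joinings are finite-to-one for asymmetric logarithmic singularities over almost every rotation (Fayad and Kanigowski, \cite{FK}) and almost every IET (Kanigowski, Ku\l aga-Przymus and Ulcigrai, \cite{KKU}). For symmetric singularities this is known under a bounded type condition, \cite{KK}. Zhai, \cite{Zhai}, proved MSJ for one asymmetric singularity over almost every rotation, and asked what happens for symmetric singularities and in higher genus. For typical symmetric flows there are recent disjointness results, \cite{FKU,BU}.

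All these results need Diophantine conditions. Kanigowski, Okunev and Zelada, \cite{KOZ}, discovered that weak mixing needs none: because the Birkhoff sums of the roof function are convex, it follows from ergodicity. We show that, up to a finite extension, the classification of joinings needs none either. The area on a quasi-minimal component need not be ergodic, but it has finitely many ergodic components, and we treat each of them.

\begin{thmA}
Let $(\phi_t)$ be a $C^\infty$ area-preserving flow on a compact, connected, orientable surface. Suppose that its set of fixed points is finite and non-empty, and that its saddles are non-degenerate. Let $\mu$ be any ergodic component of the area on a quasi-minimal component. Then $(\phi_t,\mu)$ is a finite-to-one extension of a weakly mixing flow with minimal self-joinings.
\end{thmA}

We call the factor constructed in the proof the \emph{core} of the flow.

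\begin{corB}
Let $X$ be a flow as in Theorem A, with core $X_0$.
\begin{enumerate}
\item Every ergodic joining of $X$ with an ergodic flow $Y$ is the product or is finite-to-one over $Y$. The two flows are disjoint if and only if no symmetric power $X_0^n/S_n$, $n\ge1$, is a factor of $Y$.
\item Up to time shifts of one coordinate, $X$ has finitely many ergodic two-fold self-joinings. In particular, $\{\phi_t\}$ has finite index in its measurable centralizer.
\item $X$ has finitely many factors, and each non-trivial one contains $X_0$. Moreover, $X$ is mildly mixing.
\item Two flows as in Theorem A are disjoint if and only if their cores are not isomorphic.
\end{enumerate}
\end{corB}

We deduce these statements from a theorem on special flows.

\begin{thmAp}
Let $T:[0,1)\to[0,1)$ be a minimal IET. Let $\cA$ be a finite set containing $0$, $1$ and the discontinuities of $T$, and put $d(u)=\operatorname{dist}(u,\cA)$. Let $f\in C^4([0,1]\setminus\cA)$ satisfy $\inf f>0$ and, for some $c,C>0$,
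\begin{equation}\label{e:roof}
|f^{(k)}|\le Cd^{-k}\quad(1\le k\le4),\qquad f^{(k)}\ge cd^{-k}-C\quad(k=2,4).
\end{equation}
Then the conclusions of Theorem A and Corollary B hold for every ergodic component $\mu$ of the Lebesgue measure of the special flow $T^f$.
\end{thmAp}

\begin{remark}
The finite extension cannot be omitted. The lift of a flow to a finite cover of the surface can be ergodic (by \cite{KMS}, for instance), and then the original flow is a proper factor of it. Degenerate saddles, which are allowed in \cite{KOZ}, are not covered here.
\end{remark}

\paragraph{Outline of the proof of Theorem A.}
We do not prove a Ratner property. Instead we bound the number of points, on distinct orbits, that can be pairwise dependent in a self-joining. As in King's work on mixing maps of finite rank, \cite{King}, two out of many points must occupy nearly the same position in a Rokhlin tower. We then follow this one pair along the tower. Each time the first point returns to a given place, the second one returns too, but with an offset along the flow.

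By Ratner's observation, a bounded offset must vanish unless the joining is the product. The main difficulty is that the offsets may be unbounded. We show that they nevertheless take only boundedly many values. This uses the fact that convexity, the mechanism of \cite{KOZ}, makes every limit of off-diagonal joinings absolutely continuous along the flow (Sections \ref{s:limits} and \ref{s:towers}; compare the limits along rigidity times in \cite{FL1}). A second use of convexity shows that the offsets take many values, which is a contradiction (Section \ref{s:close}). IETs with very long almost periodic stretches need a separate argument there. In Section \ref{s:proof} we apply the resulting bound twice: first to show that joinings have finite fibers, and then to count them.

\section{Background on interval exchanges and special flows}

\subsection{Reduction of Theorem A to Theorem A$'$}
By \cite[Theorem 4.1]{KOZ}, the flow on a quasi-minimal component is a special flow over a minimal IET $T$ of $[0,1)$. Its roof $f$ is smooth on $[0,1]$ outside a finite set $\cA_0\subset(0,1)$ containing the discontinuities of $T$, and tends to infinity on both sides of each point of $\cA_0$.

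Near a non-degenerate saddle there are symplectic coordinates in which the Hamiltonian is $F(xy)$ with $F'(0)\ne0$, \cite{CV}. Hence on each side of $\alpha\in\cA_0$ we have $f(\alpha\pm y)=-a(y)\log y+b(y)$, with $a,b$ smooth up to $0$ and $a(0)>0$. Let $g(u)=-\eps\log(u(1-u))$. By minimality, $g\circ T$ is singular only at discontinuities of $T$. So for small $\eps$ the cohomologous roof $f+g-g\circ T$ is bounded away from zero and satisfies \eqref{e:roof} with $\cA=\cA_0\cup\{0,1\}$.

From now on we are in the setting of Theorem A$'$, with time rescaled so that $f\ge1$. The letters $c,C$ denote positive constants that may change from line to line. Put $S_nf=\sum_{0\le i<n}f\circ T^i$ for $n\ge0$ and $S_nf=-\sum_{n\le i<0}f\circ T^i$ for $n<0$. We discard the countably many orbits meeting $\cA$. The phase space $X$ consists of the classes $[u,r]$, $r\in\R$, with
\[
[u,r+S_nf(u)]=[T^nu,r],\qquad \phi_t[u,r]=[u,r+t].
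\]
It is a Polish space on which the flow is continuous and free. If $0\le r<f(u)$, we say that $[u,r]$ \emph{lies over} $u$ at \emph{height} $r$.

A minimal IET has finitely many ergodic measures, \cite[Chapter 5]{CFS}, so $\mu$ has bounded density. For $E\subset[0,1]$ we write $\mu(E)=\mu\{[u,r]:u\in E,\ 0\le r<1\}$. This measure is $T$-invariant and ergodic, and $\bar f$ denotes the mean value of $f$ for it.

\subsection{Cells and towers}
If $|\rho|<d(T^iu)$ for all indices $i$ occurring in $S_nf(u)$, then
\begin{equation}\label{e:parallel}
T^n(u+\rho)=T^nu+\rho .
\end{equation}
An \emph{$L$-cell} is a maximal open interval $I$ with $T^iI\cap\cA=\emptyset$ for $0\le i<L$. There are at most $|\cA|L$ of them. Each endpoint of $I$ has a \emph{touching time} $i<L$, at which the corresponding endpoint of $T^iI$ lies in $\cA$. Overlapping images of $I$ move in parallel, forwards and backwards. So if $|\theta|<|I|$ and $T^{i+q}I=T^iI+\theta$ for one $i\in[0,L-q]$, then this holds for all such $i$.

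If points $v_i$ are $w$-separated and $d(v_i)\ge\ell\ge w$, then
\begin{equation}\label{e:sums}
\sum d(v_i)^{-1}\le Cw^{-1}\log(1/w),\qquad \sum d(v_i)^{-k}\le Cw^{-1}\ell^{1-k}\quad(k=2,3,4).
\end{equation}

Inducing $T$ on $\{d<\ell\}$ divides $[0,1)$ into Rokhlin towers, which we call \emph{$\ell$-towers}. Their number is bounded in terms of $|\cA|$. Their levels are intervals of length at most $\ell$, and $d\ge\ell$ on all levels but the bottom one.

The next lemma gives the convexity of Birkhoff sums in the form we need.

\begin{lemma}\label{l:convex}
If $d_0=\min_{0\le i<n}d(T^iu)>0$, then $\sum_{0\le i<n}d(T^iu)^{-2}\ge n/(16d_0)$.
\end{lemma}
\begin{proof}
Among the indices below $n/2$ there are $a_1<\dots<a_M$, $M\ge nd_0/4$, such that the points $T^{a_j}u$ are at mutual distance less than $d_0$. By \eqref{e:parallel}, this persists when all $a_j$ are shifted by the same amount within $[0,n)$. Since $a_M-a_1<n/2$, some such shift moves $a_1$ or $a_M$ to an index where the minimum is attained. This gives $M$ points with $d\le2d_0$.
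\end{proof}

\section{Background on joinings and ultraproducts}

\subsection{Joinings}
Flows act diagonally on products. A self-joining is two-fold unless stated otherwise, and is \emph{non-trivial} if it is neither the product nor off-diagonal. Call $G\subset Y\times X$ \emph{thin} if $(y,x),(y,\phi_tx)\in G$ implies $t=0$. The following is the starting point of Ratner's method.

\begin{lemma}\label{l:thin}
An ergodic non-product joining $\lambda$ of a flow $Y$ with a weakly mixing flow $X$ is carried by an invariant thin Borel set.
\end{lemma}
\begin{proof}
Take the $\lambda$-generic points in continuous models. If $(y,x)$ and $(y,\phi_tx)$ are generic, then $\lambda$ is invariant under $\mathrm{id}\times\phi_t$. For $t\neq0$ the map $\phi_t$ is ergodic, so $\lambda$ would be the product.
\end{proof}

We use two further results.

\begin{theorem}[Furstenberg \cite{Fur}, Zimmer \cite{Zim}]\label{t:FZ}
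Let $Z\to Y$ be an extension of ergodic flows. There is an increasing chain of intermediate factors $Y_\alpha$, indexed by the ordinals up to a countable ordinal $\gamma$, with the following properties. It starts at $Y_0=Y$. Each $Y_{\alpha+1}$ is a skew product over $Y_\alpha$ by isometries of a compact homogeneous space. At a limit ordinal, $Y_\alpha$ is generated by the earlier factors. All finite relative products of $Z$ over $Y_\gamma$ are ergodic.
\end{theorem}

\begin{theorem}[Ryzhikov, see \cite{RT}]\label{t:RT}
A weakly mixing flow without non-trivial ergodic two-fold self-joinings has MSJ.
\end{theorem}

\subsection{Ultraproducts}
To pass to limits we fix a non-principal ultrafilter on $\mathbb N$ and use Loeb measures, for which see \cite{Cut}. An \emph{internal} number, point, set or map is a sequence of ordinary (\emph{standard}) ones, modulo the ultrafilter. Estimates valid for each term hold for the internal object. A number is \emph{limited} if it is bounded by a standard constant, \emph{infinitesimal}, or $o(1)$, if it tends to $0$ along the ultrafilter, and \emph{appreciable} if it is limited but not infinitesimal. For numbers, $a\approx b$ means $a-b=o(1)$. The constants $c,C$ are always standard.

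An internal probability measure induces a complete $\sigma$-additive Loeb measure, denoted by the same letter. Measurable sets are approximated from inside and outside by internal sets. ``Almost every'' refers to this measure. For a variable in an internal interval of $\R$ or $\mathbb Z$, we use normalized length or counting measure.

If an internal point $z$ of a Polish space converges along the ultrafilter, we denote its limit by $z^\circ$. For points, $z\approx z'$ means that both limits exist and are equal. For a Borel probability measure $\nu$, the point $z^\circ$ exists almost surely and has law $\nu$, and $g(z)\approx g(z^\circ)$ almost surely for each Borel function $g$.

\begin{lemma}\label{l:max}
Let $R^t$ be an internal probability-preserving action of $\R$ or $\mathbb Z$, and let $E$ be a null set. Almost every $\omega$ has the following property: for every internal $H>0$, we have $R^t\omega\notin E$ for almost every $t\in[-H,H]$.
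\end{lemma}
\begin{proof}
Take internal sets $E_k\supset E$ of measure at most $4^{-k}$. By the maximal ergodic inequality, the maximal function of $1_{E_k}$ is at most $2^{-k}$ outside a set of measure $C2^{-k}$. Apply the Borel--Cantelli lemma.
\end{proof}

Call an internal $v\in[0,1]$ \emph{tempered} if the orbit of $v^\circ$ avoids $\cA$, if $S_nf(v)/n\approx\bar f$ for all unlimited $n$, and if for some standard $C$
\begin{equation}\label{e:temp}
\sum_{|i|\le n}d(T^iv)^{-1}\le Cn^{1.01}\qquad\text{for all internal }n\ge1 .
\end{equation}
In that case we also call $[v,r]$ tempered for limited $r$. Applying the ergodic theorem to $f$ and to the integrable function $d^{-1/1.01}$, we see that $\mu$-almost every point is tempered. From \eqref{e:roof}, \eqref{e:parallel} and \eqref{e:temp} we get the following, which will often be used without comment.

\begin{lemma}\label{l:shadow}
Let $v$ be tempered, $n\ge1$ and $\rho n^{1.01}\approx0$. Then $T^i(v+\rho)=T^iv+\rho$ and $S_if(v+\rho)\approx S_if(v)$ whenever $i/n$ is limited. Hence, for $|t|\le n$, we have $[v+\rho,t]\approx[v,t]$ as soon as one of these points has a limit.
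\end{lemma}

\section{Limits of off-diagonal joinings}\label{s:limits}

Call internal times $s_1,\dots,s_B$ \emph{separated} if $s_i-s_j$ is unlimited for $i\ne j$. For a universally measurable $Z\subset X^B$ put
\[
\|Z\|=\sup\ \mu\big\{z:((\phi_{s_1}z)^\circ,\dots,(\phi_{s_B}z)^\circ)\in Z\big\},
\]
where the supremum is over separated times. For a Borel set $G\subset X^2$ let $G^{(B)}$ be the analytic set of those $(x_1,\dots,x_B)$ for which some $y$ satisfies $(y,x_j)\in G$ for all $j$.

\begin{definition}
A self-joining is \emph{$(B,\eta)$-sparse} if it is carried by an invariant Borel set $G$ with $\|G^{(B)}\|\le\eta$.
\end{definition}

\begin{proposition}\label{p:sparse}
The flow is weakly mixing, and for every $\eta>0$ the following hold.
\begin{enumerate}
\item[(a)] Each ergodic non-product self-joining is $(B,\eta)$-sparse for some $B$.
\item[(b)] For each $p\in(0,1)$ there is a finite Borel partition $\mathcal P$ of $X$ such that $\cD=\bigcup_{P\in\mathcal P}P\times P$ has $\mu\otimes\mu(\cD)<p$, and every ergodic self-joining $\lambda$ with $\lambda(\cD)\ge p$ is $(\lceil2/p\rceil,\eta)$-sparse.
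\item[(c)] Each ergodic self-joining that is finite-to-one over both coordinates is $(2,\eta)$-sparse.
\end{enumerate}
\end{proposition}

\subsection{Shearing}
Let $s$ be unlimited and let $z=[u,r]$ lie over $u$. Suppose that $z$ and $\phi_sz$ have limits. Then $\phi_sz$ lies over $T^nu$ with $n$ unlimited and $|n|\le2|s|$. With $i$ running over the indices in $S_nf(u)$, put
\[
d_s(z)=\min_i d(T^iu),\qquad K=\sum_i d(T^iu)^{-2},\qquad \sigma(\rho)=S_nf(u+\rho)-S_nf(u).
\]
By minimality $d_s\approx0$, so $n/K\approx0$ by Lemma \ref{l:convex}. Thus \eqref{e:roof} gives
\begin{equation}\label{e:curv}
cK\le|\sigma''(\rho)|\le CK\qquad\text{for }|\rho|\le d_s/2 .
\end{equation}
For such $\rho$ we have $[u+\rho,r]\approx z$, and $\phi_s[u+\rho,r]\approx\phi_{s-\sigma(\rho)}z$ if $\sigma(\rho)$ is limited. Define the \emph{stretch} $\Sigma_s(z)=|\sigma'(0)|d_s+Kd_s^2$. It is at least $1$.

\begin{lemma}\label{l:shear}
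There are constants $C_0,C$ with the following property. Let $s$ be unlimited, let $R\ge1$ and $\eta>0$ be standard, and let $Z\subset X^2$ be universally measurable. Suppose that each point $z$ of a measurable set $E$ satisfies $\Sigma_s(z)\ge R$, $(z^\circ,(\phi_sz)^\circ)\in Z$ and
\[
\Leb\{|t|\le C_0R:(z^\circ,\phi_t(\phi_sz)^\circ)\in Z\}\le\eta R .
\]
Then $\mu(E)\le C\eta^{1/2}$.
\end{lemma}
\begin{proof}
For $z\in E$ let $\rho_0\in(0,d_s]$ solve $|\sigma'(0)|\rho_0+K\rho_0^2=R$. Consider the arc $\{[u+\rho,r]:|\rho|<\rho_0/2\}$. On it $|\sigma|\le C_0R$. By \eqref{e:curv}, either $|\sigma''|\ge cR/\rho_0^2$ on the whole arc, or $|\sigma'|\ge cR/\rho_0$ on the whole arc. In both cases the $\sigma$-preimage of a set $V\subset\R$ has density at most $C(\Leb(V)/R)^{1/2}$ in the arc. By regularity the same bound holds for $\sigma^\circ$.

So any internal $E'\subset E$ has density at most $C\eta^{1/2}$ in the arc around each of its points. At each height $r$, cover $E'$ by such arcs with overlap at most two. These arcs project into $\{f>r-1\}$, so integrating in $r$ gives $\mu(E')\le C\eta^{1/2}$.
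\end{proof}

Taking $R=1$ we obtain:

\begin{corollary}\label{c:null}
If $\{t:(x,\phi_tx')\in Z\}$ is countable for all $x,x'$, then $\|Z\|=0$.
\end{corollary}

\subsection{Proof of Proposition \ref{p:sparse}}
Suppose that $|e|=1$ and $e\circ\phi_t=\exp(2\pi i\alpha t)e$ on an invariant set of full measure, with $\alpha\ne0$. If $s$ is an unlimited integer multiple of $1/\alpha$, then $e(z^\circ)=e((\phi_sz)^\circ)$ almost surely. This contradicts Corollary \ref{c:null}, so the flow is weakly mixing.

For (c), choose $G$ with all sections finite. Then $G^{(2)}$ has finite sections and $\|G^{(2)}\|=0$.

For (b), cut $[0,1)$ into intervals of length $\vartheta$ and partition $X$ according to the fractional part of the height. Lemma \ref{l:shear} gives $\|\cD\|\le C\vartheta^{1/2}$, and $\mu\otimes\mu(\cD)\le C\vartheta$. Let $G$ consist of the pairs that visit $\cD$ with lower frequency at least $p$, and let $B=\lceil2/p\rceil$. We have
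\[
\sum_{j\le B}1_\cD(y,x_j)\le1+\sum_{i<j\le B}1_\cD(x_i,x_j).
\]
So on $G^{(B)}$ the lower time average of the last sum is at least $1$. Fatou's lemma and the invariance of $\mu$ give $\|G^{(B)}\|\le B^2\|\cD\|$, and it suffices to take $\vartheta$ small.

Part (a) is a second moment argument, given in Appendix \ref{a:sparse}.\qed

\section{Orbits of pairs in Rokhlin towers}\label{s:towers}

\subsection{Good pairs}
Let $\lambda$ be a self-joining carried by an invariant Borel set $G$. The pairs $\omega=([u,0],x')$ form a cross-section. Its return map preserves the measure induced by $\lambda$, and the $m$-th iterate of $\omega$ is $\omega_m=\phi_{S_mf(u)}\omega$.

Fix an internal integer $h$ and finitely many infinitesimals $\ell$. There is a set of \emph{good} internal pairs, of full measure and invariant under limited times, such that each good $\omega$ satisfies:
\begin{enumerate}
\item[(G1)] $\omega^\circ\in G$. Both coordinates are tempered and, for each of the given $\ell$, lie over $\ell$-towers of appreciable measure.
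\item[(G2)] For every $H$, the pair $\phi_t\omega$ is good for almost every $t\in[-H,H]$.
\item[(G3)] If $\omega$ is in the cross-section, then for every $H$ the pairs $\omega_j$ and $\omega_{jh}$ are good for almost every integer $j\in[-H,H]$.
\end{enumerate}
Indeed, (G1) holds almost surely at all limited times. Apply Lemma \ref{l:max} to the flow, to the return map and to its $h$-th power, and remove the exceptional pairs together with their translates by limited times. Repeat this countably many times.

If $z$ lies over an $\ell$-tower $\cT$, its \emph{pass} is the time interval around $0$ during which its orbit climbs $\cT$ from bottom to top. The next lemma turns information on a single pass into information on a set of large measure.

\begin{lemma}\label{l:pass}
Let $\ell$ be any positive infinitesimal, and let $z$ be a coordinate of a good pair lying over the $\ell$-tower $\cT$. Let $Z\subset X^B$ be invariant and let $s_1,\dots,s_B$ be separated, with $|s_j|\le\ell^{-0.9}$. If $((\phi_{t+s_j}z)^\circ)_{j\le B}\in Z$ for almost every $t$ in the pass of $z$, then $\mu(\cT)\le\|Z\|$.
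\end{lemma}
\begin{proof}
Since $z$ is tempered, the pass lasts at most $C$ times the number of levels. It spends time at least $1$ over each level. So, by (G2), it meets almost every level in a tempered point $v$ with $([v,s_j]^\circ)_j\in Z$. By Lemma \ref{l:shadow} and invariance, $([v',r+s_j]^\circ)_j\in Z$ for all $v'$ in that level and all $r\in[0,1)$. All levels have the same measure, and the claim follows.
\end{proof}

\subsection{The choice of a tower}
For an interval $J$, let $kJ$ be the concentric interval that is $k$ times longer.

\begin{lemma}\label{l:tower}
There are an internal interval $J$ of infinitesimal length $w$ and an internal integer $h$ such that $h\mu(J)$ is appreciable, the intervals $T^i(5J)$, $0\le i<h$, are disjoint and avoid $\cA$, and one of the following holds.
\begin{enumerate}
\item[(I)] For every infinitesimal $\ell$, all $\ell$-towers of appreciable measure have height less than $\ell^{-1.01}$.
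\item[(II)] On $5J$ the map $T^h$ is the translation by some $\theta$ with $0<|\theta|\le Ch^{-1.01}$. Some $T^iJ$, $0\le i<h$, is within $Cw$ of $\cA$. The function $\tau=S_hf$ satisfies $c\le w^2\tau''\le C$ and $|\tau'|\ge c/w$ on $3J$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (I) holds, take an $\ell$-tower of appreciable measure and cut its base into a large standard number of equal parts. As $\mu$ has bounded density, one of the parts away from the ends can serve as $J$.

Otherwise some $\ell$-tower $\cT$ of appreciable measure has height $H+1\ge\ell^{-1.01}$. Take $v$ in the level above the base, so that $d(T^iv)\ge\ell$ for $0\le i<H$. Let $h\ge1$ be minimal such that $\theta=T^hv-v$ satisfies $|\theta|\le\ell/10$. The pigeonhole principle and \eqref{e:parallel} give $h\le11/\ell$ and $T^{i+h}v=T^iv+\theta$ for $i\le H$. By minimality of $T$, $\theta\ne0$ and $h$ is unlimited. The $h$-cell $J_0$ of $v$ contains the $\ell$-neighborhoods of the points $v+j\theta$, $0\le j\le H/h-1$.

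Let $J_1=J_0\cap(J_0-\theta)$. Its first $2h$ images avoid $\cA$. If $T^iJ_1$ met $J_1$ for some $0<i<h$, it would lie in $J_0$ by the maximality of cells. Then $|T^iv-v|\le|\theta|$, contrary to the choice of $h$. So the intervals $T^iJ_1$, $0\le i<h$, are disjoint. This gives $(H/h-3)|\theta|\le|J_1|\le1/h$, and so $|\theta|\le2/H\le Ch^{-1.01}$.

These intervals contain almost every level of $\cT$, so $h\mu(J_1)$ is appreciable. Since $J_0$ has a touching time and $|J_0|\le2/h$, we have $\tau''\ge ch^2$ on $J_0$. Choose $J\subset J_1$ as before, so that moreover $5J$ avoids the critical point of $\tau$, if there is one. The upper bound on $\tau''$ follows from \eqref{e:sums}.
\end{proof}

We fix $J,w,h$ once and for all, and allow constants to depend on them. Note that $hw$ is appreciable. In (G1) we take $\ell=h^{-0.1}$ and $\ell=h^{-0.75}$. We also fix a standard $\eta_0>0$ smaller than half the measure of each $h^{-0.1}$-tower of appreciable measure.

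\section{Pairwise dependent points}\label{s:close}

The goal of this section is the following bound.

\begin{theorem}\label{t:clique}
For every $B$ there is $N(B)$ such that no ergodic $N(B)$-fold self-joining has all its two-fold marginals $\lambda_{ij}$, $i\ne j$, non-trivial and $(B,\eta_0)$-sparse.
\end{theorem}

Call a pair \emph{$\eps$-close} if it has the form $([u,t_1],[u',t_2])$ with
\[
u,u'\in J,\qquad |u'-u|\le\eps w,\qquad 0\le t_1\le t_2<h,\qquad t_2-t_1\le\eps h .
\]

\begin{proposition}\label{p:close}
For every $B$ there is a standard $\eps>0$ such that the $\eps$-close pairs form a null set for every non-trivial ergodic $(B,\eta_0)$-sparse self-joining $\lambda$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:clique}]
The set $\{[u,t]:u\in J,\ 0\le t<h\}$ has appreciable measure $h\mu(J)$. Cut it into $\lceil1/\eps\rceil^2$ equal rectangles. If $Nh\mu(J)\ge\lceil1/\eps\rceil^2+1$, then in any $N$-fold self-joining two coordinates lie in the same rectangle with positive probability. Taken in a suitable order, they are $\eps$-close.
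\end{proof}

We turn to Proposition \ref{p:close}. By Lemma \ref{l:thin} and Proposition \ref{p:sparse}(a), after taking a countable intersection, $\lambda$ is carried by an invariant thin set $G$ with $\|G^{(B)}\|\le\eta_0$ and $\inf_{B'}\|G^{(B')}\|=0$. As $\lambda$ is ergodic and not off-diagonal, we may assume that $G$ contains no pair $(x,\phi_tx)$.

Consider a good $\eps$-close pair. Put $\delta=u'-u$, $r=t_2-t_1$, $u_m=T^mu$ and $u_m'=T^mu'$. The orbit of the pair meets the cross-section in the points
\[
\omega_m=(x_m,x'_m)=([u_m,0],[u'_m,r_m]),\qquad r_m=r+S_mf(u)-S_mf(u').
\]
For $0\le m\le h$ we have $u_m'=u_m+\delta$ and, by \eqref{e:sums},
\begin{equation}\label{e:rm}
|r_m-r|\le C|\delta|w^{-1}\log h .
\end{equation}
Call $m$ good if $\omega_m$ is good. By (G3), almost every $m\in[0,h]$ is good. For such $m$ the number $r_m$ is unlimited, since otherwise the two coordinates of $\omega_m^\circ$ would lie on one orbit. Let $x_m'$ lie over $u'_{m+n_m}$. This point is tempered, so $n_m/r_m\approx1/\bar f$.

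\subsection{Proof of Proposition \ref{p:close} in case (I)}
We show that no good pair is $\eps$-close.

Suppose first that $r\le h^{1/2}$. Take a good $m\le h$ and $\ell=h^{-0.75}$. By (I), the pass of $x_m$ lasts less than $h^{0.8}$. During it, $\phi_t\omega_m\approx(\phi_tx_m,\phi_{t+r_m}x_m)$ for almost every $t$. Lemma \ref{l:pass} with the times $0,r_m$ gives $\|G\|>0$, which contradicts Corollary \ref{c:null}.

So assume $r>h^{1/2}$. We choose standard constants in this order: $\zeta$ small, $M$ large, $Q$ large in terms of $B$, and $\eps$ small. In Steps 1 and 3 the constants $c,C$ may depend on $\zeta$, but not on $M,Q,\eps$. Put $W=\lfloor r/(2\bar f)\rfloor$ and $L=(M+3)W\le(M+3)\eps h$. Then $W<n_m<3W$ for good $m\le h$.

\step{Step 1. Choosing a cell.}
For an $L$-cell $I$, let $I'$ and $I''$ consist of the points of $I$ at distance at least $\zeta|I|$ and $\zeta|I|/2$ from its ends. For each $i<L$, the values of $d\circ T^i$ on $I''$ are at least $\zeta|I|/2$ and agree up to a factor $C$.

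Call $I$ \emph{periodic} if $T^qI=I+\theta$ for some $0<q\le L/2$ and $|\theta|\le\zeta|I|/4$. A periodic cell has a touching time less than $q$. For example, if $\theta>0$ and the left endpoint touched $\cA$ at a time $i\ge q$, then $T^{i-q}I$ would meet $\cA$. If $I$ is not periodic, then the points $T^iv$, with $i$ in either half of $[0,L)$, are $\zeta|I|/4$-separated. Hence in that case
\begin{equation}\label{e:nonper}
|I|\le C/L,\qquad \sum_{0\le i<L}d(T^iv)^{-2}\le C|I|^{-2}\quad(v\in I'').
\end{equation}

Among the indices $0\le m\le h/2$, discard those for which the cell $I$ of $u_m$ has $u_m\notin I'$, or has $|I|<Qw$, or has no touching time below $MW$. Cells of the last kind are not periodic and there are at most $3W|\cA|$ of them, so their total length is at most $C/M$. Thus the discarded points lie in at most $2|\cA|L$ intervals of total length at most $2\zeta+|\cA|LQw+C/M$. The points $u_m$ are $w$-separated, so with our choice of constants at most $h/5$ indices are discarded.

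Next discard $m$ if $\zeta|I|/2>\ell$, where $\ell=(L/2)^{-1/1.01}$. For such $m$ the level $T^mJ\subset I''$ lies in $\ell$-towers of height at least $L>\ell^{-1.01}$. By (I), these $m$ form a null set. For the remaining cells,
\begin{equation}\label{e:size}
|I|\le h^{-0.49},\qquad |I|L^{1.01}\le h^{0.025},\qquad L|I|^2\approx0 .
\end{equation}

For a remaining periodic cell take $q$ minimal. Then $q\le C/|I|$. Also $|\theta|\ge w$, because $u_{m+q}=u_m+\theta$. Put
\[
k=\min\big(\lfloor\zeta|I|/(4|\theta|)\rfloor,\lfloor h/(10q)\rfloor\big),\qquad p=kq .
\]
Then $p\le h/10$, $c|I|\le k|\theta|\le\zeta|I|/4$ and $u_{m+p}=u_m+k\theta$. For other cells put $p=0$. The map $m\mapsto m+p$ preserves cells and is injective. So after discarding another null set, $m+bW$ and $m+p+bW$ are good for all integers $0\le b\le M$.

An internal set of at least $h/4$ indices remains. Fix a cell $I$ containing at least $h|I|/4\ge c|I|/w\ge cQ$ of the corresponding points. If $Q$ is large, we can select among them $4B^2$ points $u_m$ whose mutual distances are appreciable multiples of $|I|$. Let $\mathcal S$ be the set of their indices, and fix $m_0\in\mathcal S$.

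\step{Step 2. The offsets take few values.}
For $0\le b\le M$ let $n(b)=n_{m_0+bW}$. For $m\in\mathcal S\cup(\mathcal S+p)$ define
\[
\sigma_b(m)=r_{m+bW}-S_{n(b)}f(u'_{m+bW}),\quad\text{so that}\quad x'_{m+bW}=[u'_{m+bW+n(b)},\sigma_b(m)].
\]
We claim that $\sigma_b$ takes fewer than $B$ values modulo infinitesimals.

Put $(y,z)=\omega_{m_0+bW}$ and $s(m)=\sigma_b(m)-\sigma_b(m_0)$. By \eqref{e:rm}, \eqref{e:size} and \eqref{e:temp} for $z$, we have $|s(m)|\le h^{0.03}$. By (I), the pass of $z$ through its $h^{-0.1}$-tower lasts less than $h^{0.2}$. So Lemma \ref{l:shadow} and (G2) give, for $t=0$ and for almost every $t$ in this pass,
\[
\big((\phi_ty)^\circ,(\phi_{t+s(m)}z)^\circ\big)=(\phi_t\omega_{m+bW})^\circ\in G .
\]
Since $G$ is thin, two values of $s$ at limited distance are at infinitesimal distance. If $B$ values were separated, Lemma \ref{l:pass} would give $\|G^{(B)}\|>\eta_0$. This proves the claim.

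\step{Step 3. Convexity.}
Suppose that $I$ is not periodic. We have $\sigma_b(m)=r_m+\Phi_b(u_m)$, where
\[
\Phi_b(v)=\big(S_{bW}f(v)-S_{bW}f(v+\delta)\big)-S_{n(b)}f(T^{bW}v+\delta).
\]
For $v\in I''$ the points $T^iv$, $i<L$, are $w$-separated, because they are a translate of a piece of the orbit of $u$ in the tower. So by \eqref{e:sums} the second derivative of the bracket on $I'$ is at most $C|\delta|w^{-1}|I|^{-2}\le C\eps|I|^{-2}$ in absolute value.

Choose $b'$ such that $[b'W,(b'+1)W)$ contains a touching time. By \eqref{e:roof} and \eqref{e:size}, $\Phi_{b'}''\le-(c-C\eps)|I|^{-2}$ on $I'$. By \eqref{e:nonper} there is also $b$ with $|\Phi_b''|\le C(M^{-1}+\eps)|I|^{-2}$ on $I'$. Hence $\Psi=\Phi_b-\Phi_{b'}$ satisfies $\Psi''\ge c|I|^{-2}$.

On the other hand, $\Psi(u_m)=\sigma_b(m)-\sigma_{b'}(m)$. By Step 2, $\Psi$ takes the same value, up to infinitesimals, at three of the selected points. Their second divided difference shows that $|I|^2\Psi''\approx0$ somewhere in $I'$, a contradiction.

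Suppose now that $I$ is periodic. Choose $b$ such that $[bW,(b+1)W)$ contains a touching time less than $q$. Let $F(v)=S_{n(b)}f(T^{bW}v)$, so that $F^{(4)}\ge c|I|^{-4}$ on $I''$. We have $\sigma_b(m+p)-\sigma_b(m)=\Psi(u_m)$, where now
\[
\Psi(v)=\big(S_pf(T^{bW}v)-S_pf(T^{bW}v+\delta)\big)-\big(F(v+\delta+k\theta)-F(v+\delta)\big).
\]
For $v\in I'$, the orbit in the first bracket consists of the points $T^i(v+j\theta)$ with $0\le j<k$ and $bW\le i<bW+q\le L$. They are at distance at least $3\zeta|I|/4$ from $\cA$, and they are $w$-separated as before. So the third derivative of the first bracket is at most $C\eps|I|^{-3}$ in absolute value. That of the second equals $k\theta F^{(4)}(\xi)$ for some $\xi\in I''$. Hence $|\Psi'''|\ge c|I|^{-3}$ on $I'$. By Step 2, however, $\Psi$ takes the same value, up to infinitesimals, at four of the selected points. This is again a contradiction.\qed

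\subsection{Proof of Proposition \ref{p:close} in case (II)}
Now the orbit goes around the tower many times, moving by $\theta$ at each turn. Put $\Delta=\tau(u)-\tau(u')$. By \eqref{e:rm}, $|\Delta|\le C|\delta|w^{-1}\log h$.

\step{Step 1. The two periods agree.}
Let $P=\lfloor\log^2h\rfloor$ and take a good $m\in[0,h)$. Since $P^2|\theta|w^{-1}\log h\approx0$, it follows from \eqref{e:sums} that
\[
\phi_t\omega_{m+jh}\approx(\phi_tx_m,\phi_{t+j\Delta}x'_m)
\]
whenever $0\le j\le P$, $t/h$ is limited and the left side has a limit. By (G3), $m+jh$ is good for almost every $j\le P$. As $G$ is thin, $P\Delta$ cannot be appreciable.

If $P\Delta$ were unlimited, then for any standard $B'$ we could choose $B'$ such values of $j$ with the times $j\Delta$ separated. The pass of $x'_m$ through its $h^{-0.1}$-tower $\cT$ lasts at most $Ch$, because each turn comes within $Cw$ of $\cA$. Lemma \ref{l:pass} would give $\mu(\cT)\le\inf_{B'}\|G^{(B')}\|=0$, contrary to (G1).

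Thus $P\Delta\approx0$. Since $|\tau'|\ge c/w$, also $P\delta/w\approx0$. Consequently $S_mf(v+\delta)\approx S_mf(v)$ for $v\in2J$ and $m/h$ limited. In particular $r_m\approx r$ for such $m$, and $r$ is unlimited.

\step{Step 2. The offset does not change across the tower.}
Let $m$ be good with $m/h$ limited. Put $n=n_m$ and
\[
F(v)=S_nf(T^mv),\qquad \kappa_m=w^2\sum_{m\le i<m+n}d(u_i')^{-2}.
\]
Then $\kappa_m\le C$, and $c\kappa_m-o(1)\le w^2F''\le C\kappa_m$ on $2J$. Let $k=\lfloor w/(2|\theta|)\rfloor$. For $0\le j\le k$ put
\[
\sigma(j)=\sum_{0\le i<j}\big(\tau(u+i\theta)-\tau(u'+i\theta)\big)-F(u'+j\theta)+F(u').
\]
If $\sigma(j)$ is limited, then $\omega_{m+jh}\approx(x_m,\phi_{\sigma(j)}x_m')$. So $\sigma(j)$ is not appreciable when $m+jh$ is good. The first differences of $\sigma$ are infinitesimal, and its second differences have the form
\begin{equation}\label{e:second}
-\theta^2\big(\beta\tau''(\xi_j)+F''(\xi'_j)\big),\qquad\beta=\delta/\theta,\quad \xi_j,\xi_j'\in2J .
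\end{equation}

We claim that $\sigma\approx0$ on $[0,k]$. If not, let $k'$ be the first index at which $|\sigma|$ reaches some standard positive level. On $[0,k']$ the sequence $\sigma$ is bounded and its second differences are $O(k'^{-2})$. For limited $\beta$ this is clear from \eqref{e:second}. For unlimited $\beta$ it follows from boundedness, because the second differences then have one sign and comparable sizes. So the first differences are $O(1/k')$, and $\sigma$ is appreciable on a positive proportion of $[0,k']$. This contradicts (G3) and proves the claim.

Comparing the values of $\sigma$ at $0$, $\lfloor k/2\rfloor$ and $2\lfloor k/2\rfloor$, we find that an average of the numbers $w^2(\beta\tau''(\xi_j)+F''(\xi_j'))$ is infinitesimal. Therefore
\[
|\beta|\le C\kappa_m+o(1),\qquad\kappa_m\le C|\beta|+o(1).
\]
Here $\beta$ does not depend on $m$. By \eqref{e:sums} and averaging, some good $m\in[0,h)$ has $\kappa_m\le Cr/h$. Hence $\kappa_m\le Cr/h+o(1)\le C\eps$ for all the $m$ under consideration. If $r/h$ were appreciable, some good window $[m,m+n_m)$ would contain an index with $d(u_i')\le Cw$, and then $\kappa_m\ge c$. For small $\eps$ this is impossible. So $r/h$, $\beta$ and all $\kappa_m$ are infinitesimal.

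The second differences of $\sigma$ are now $o(k^{-2})$, so $k\sigma(1)\approx\sigma(k)\approx0$. In terms of the number $D=\Delta/\theta$, which does not depend on $m$, this gives
\begin{equation}\label{e:drift}
wF'(u')\approx wD,\qquad |wD|\le\log h .
\end{equation}

\step{Step 3. Returns inside the tower.}
Let $m,\tilde m$ be good, with $m/h$ and $\tilde m/h$ limited, and let $\rho/w$ be limited. Since $\kappa_m\approx0$, the conditions $u'_{\tilde m}=u'_m+\rho$ and $u'_{\tilde m+n_m}=u'_{m+n_m}+\rho$ are equivalent by \eqref{e:parallel}. When they hold, \eqref{e:drift} and Taylor's formula give $S_{n_m}f(u'_{\tilde m})-S_{n_m}f(u'_m)\approx\rho D$, and so
\begin{equation}\label{e:return}
\omega_{\tilde m}\approx(x_m,\phi_{-\rho D}x'_m).
\end{equation}

Suppose that the $\eps$-close pairs have positive measure. For such a pair let $T^mJ$ be the level under its first coordinate. Let $T^{m_1}J,T^{m_2}J,\dots$ be the next levels of the tower in the left-to-right order of $[0,1]$, and let $\rho_j=u_{m_j}-u_m$. These numbers are $w$-separated and at least $w$. For each standard $j$ the map $\omega_m\mapsto\omega_{m_j}$ is injective and is piecewise a power of the return map, so it preserves measure. Hence all $m_j$ are almost surely good. The mean of $\rho_j$ over the levels is at most $j/h$, so $\rho_j/w$ is almost surely limited.

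Assume first that $wD$ is unlimited on a set of pairs of positive measure. Choose a standard $\eta>0$ so small that, for every $\ell$, the points over $\ell$-towers of measure at most $2\eta$ have less than a third of that measure. Choose $B'$ with $\|G^{(B')}\|\le\eta$. If $Q$ is a large standard number and $\ell=Qw$, there is a pair in our set such that $m,m_1,\dots,m_{B'}$ are good, $\rho_{B'}<\ell$, and $x_m'$ lies over an $\ell$-tower $\cT$ with $\mu(\cT)>2\eta$.

The pass of $x'_m$ lasts at most $Ch$. By \eqref{e:parallel}, $u'_{i+m_j-m}=u'_i+\rho_j$ for all indices $i$ of this pass, except possibly the first. By (G2) and (G3), for almost every $t$ in the pass, $\phi_t\omega_m$ is within limited time of a good $\omega_{m'}$ such that $m'+n_{m'}$ is such an index and all $m'+m_j-m$ are good. By \eqref{e:return}, $((\phi_{t-\rho_jD}x_m')^\circ)_{j\le B'}\in G^{(B')}$ for these $t$. The times $-\rho_jD$ are separated, so Lemma \ref{l:pass} gives $\mu(\cT)\le\eta$, a contradiction.

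So $wD$ is almost surely limited. Then \eqref{e:return} with $\tilde m=m_1$ and the thinness of $G$ give $wD\approx0$. For such a pair, \eqref{e:drift} shows that $([T^mv,0],[T^mv,r])\approx\omega_m$ for every good $m\in[0,h)$ and every $v\in J$. Thus $(z^\circ,(\phi_rz)^\circ)\in G$ on a set of measure $h\mu(J)$. As $r$ is unlimited, this contradicts Corollary \ref{c:null}.\qed

\section{Proof of Theorem A$'$}\label{s:proof}

\subsection{Joinings have finite fibers}
\begin{proposition}\label{p:finite}
Every ergodic non-product joining $\lambda$ of an ergodic flow $Y$ with $X$ is finite-to-one over $Y$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{t:FZ} to $Z=(Y\times X,\lambda)\to Y$. By ergodicity, the conditional laws of $x$ given $Y_\alpha$ are either non-atomic or uniform on a fixed finite number of points. In the first case call $\alpha$ \emph{diffuse}. By Lemma \ref{l:thin} these laws then give no mass to any orbit. So in a relative product of copies of $Z$ over a diffuse $Y_\alpha$, the coordinates $x_i$ lie almost surely on distinct orbits. Suppose that $0$ is diffuse.

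If $\gamma$ is diffuse, consider the $N$-fold relative product over $Y_\gamma$. It is ergodic, and all pairs $(x_i,x_j)$ have the same law, which does not depend on $N$. This law is not off-diagonal. It is not the product either, since $x$ is not independent of $Y_\gamma$. For large $N$, Proposition \ref{p:sparse}(a) and Theorem \ref{t:clique} give a contradiction.

Otherwise let $\alpha$ be the first ordinal that is not diffuse, and let $k$ be the number of atoms of the conditional laws over $Y_\alpha$. Take $\mathcal P$ and $\cD$ from Proposition \ref{p:sparse}(b) with $p=1/(8k)$ and $\eta=\eta_0$. For $z\in Z$ let $F(z)$ be the set of elements of $\mathcal P$ charged by the conditional law. Then $F$ is $Y_\alpha$-measurable and takes finitely many values. The set $F(z)$ has at most $k$ elements, and one of them contains $x$.

We claim that there is $\beta<\alpha$ such that, for every $N$, a set of positive measure of ergodic components of the $N$-fold relative product over $Y_\beta$ satisfies
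\begin{equation}\label{e:agree}
\operatorname{Prob}\big(F(z_i)=F(z_1)\big)\ge1/2\qquad\text{for all }i .
\end{equation}
In almost every component each $z_i$ has law $\lambda$. If $\alpha$ is a limit ordinal, choose $\beta$ so that $F$ agrees with a $Y_\beta$-measurable function on a set of measure at least $3/4$. If $\alpha=\beta+1$, Lusin's theorem gives $\eps>0$ and a subset of $Y_\alpha$ of measure at least $3/4$ on which any two points of one fiber at distance less than $\eps$ have the same value of $F$. The event that the images of $z_1,\dots,z_N$ in $Y_\alpha$ are at mutual distance less than $\eps$ is invariant and has positive probability. This proves the claim.

Fix such a component in which the $x_i$ lie on distinct orbits. Consider any $4k$ indices. By \eqref{e:agree}, on average at least $2k$ of the corresponding points $x_i$ lie in elements of $F(z_1)$. So on average at least $k$ pairs of them lie in $\cD$, and some pair has $\lambda_{ij}(\cD)\ge1/(8k)$. If $N$ is large, Ramsey's theorem gives $N(16k)$ indices all of whose pairs have this property. Their two-fold marginals are non-trivial and $(16k,\eta_0)$-sparse, which contradicts Theorem \ref{t:clique}.
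\end{proof}

\subsection{Construction of the core}
By Proposition \ref{p:finite}, every ergodic non-product self-joining is finite-to-one over both coordinates. Call two of them equivalent if they differ by some $\mathrm{id}\times\phi_t$.

Let $\lambda_1,\dots,\lambda_N$ be inequivalent. Take an ergodic component $(x_0,x_1,\dots,x_N)$ of their relative product over the first coordinate. The law of each pair $(x_i,x_j)$ is finite-to-one over both coordinates. For distinct $i,j\ge1$ it is not off-diagonal, by inequivalence. Proposition \ref{p:sparse}(c) and Theorem \ref{t:clique} give $N<N(2)$. So there are finitely many classes.

Let now $\lambda_1,\dots,\lambda_N$ represent all classes, with $\lambda_1$ the diagonal. Let $A(x)$ be the union of their fibers over $x$. Then $x\in A(x)$ and $A(\phi_tx)=\phi_tA(x)$. Considering generic points as in Lemma \ref{l:thin}, we see that $A(x)$ consists almost surely of a fixed number $k$ of points on distinct orbits.

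Choose $x'$ uniformly in $A(x)$ and $x''$ uniformly in $A(x')$. The law of $(x,x'')$ is a self-joining with finite fibers, so its ergodic components are equivalent to the $\lambda_i$. Hence $A(x')$ lies on the same $k$ orbits as $A(x)$. For $x'$ on one of these orbits, let $t(x,x')$ be the average, over the $k$ orbits, of the time from the point of $A(x)$ to the point of $A(x')$. Then
\[
t(x,x'')=t(x,x')+t(x',x''),\qquad t(\phi_ax,\phi_bx')=t(x,x')+b-a .
\]
So $\{t=0\}$ is an invariant equivalence relation whose classes have one point on each of the $k$ orbits. By ergodicity, $t$ is constant almost everywhere for each $\lambda_i$. After shifting the $\lambda_i$, we may therefore assume that $A(x)$ is the class of $x$.

Let $\pi:X\to X_0$ be the factor map $x\mapsto A(x)$. It has finite fibers, and $X_0$ is weakly mixing. Any ergodic self-joining of $X_0$ lifts to an ergodic self-joining of $X$. The lift is the product or a shift of some $\lambda_i$, and the latter projects to an off-diagonal joining. By Theorem \ref{t:RT}, $X_0$ has MSJ. This proves the conclusion of Theorem A.

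\subsection{Proof of Corollary B}
These are the usual arguments for systems with MSJ, see \cite{JR}. Item 2 was proved above, since each element of the centralizer gives an ergodic graph joining.

The first part of item 1 is Proposition \ref{p:finite}. If $Y$ and $X$ are not disjoint, then it gives, together with Lemma \ref{l:thin}, an equivariant map from $Y$ to the $n$-point subsets of $X_0$ lying on distinct orbits. Ordering these points at random gives a self-joining of $X_0$, which is the product by MSJ. So $X_0^n/S_n$ is a factor of $Y$. Conversely, $X_0^n/S_n$ is not disjoint from $X_0$.

For item 3, let $Y$ be a non-trivial factor. By Proposition \ref{p:finite} its fibers are finite. So points $x,x'$ of one fiber satisfy $\pi(x')=\phi_{s(x,x')}\pi(x)$ for some cocycle $s$. The average $b(x)$ of $s(x'',x)$ over $x''$ in the fiber is invariant, hence constant. Thus $s(x,x')=b(x')-b(x)=0$, and $Y$ contains $X_0$. The factor $Y$ is determined by the set of those $\lambda_i$ whose two coordinates it identifies, so there are finitely many factors.

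If a non-trivial factor were rigid, $X_0$ would be rigid. Then $\pi((\phi_sz)^\circ)=\pi(z^\circ)$ almost surely for some unlimited $s$, contrary to Corollary \ref{c:null}. So $X$ is mildly mixing.

For item 4, an ergodic non-product joining of the two flows projects to a joining of their cores that is finite-to-one over both. By MSJ each fiber lies on one orbit, and by Lemma \ref{l:thin} it is a single point. So this joining is the graph of an isomorphism. The converse is clear.\qed

\appendix
\section{Proof of Proposition \ref{p:sparse}(a)}\label{a:sparse}

Let $\lambda$ be an ergodic non-product self-joining. Choose continuous functions $a,g:X\to[-1,1]$ with $\int g\,d\mu=0$ and $\kappa=\int a(y)g(x)\,d\lambda(y,x)>0$. For a standard $H>0$ put
\[
\Gamma(x,x')=\frac1H\int_0^Hg(\phi_tx)g(\phi_tx')\,dt,
\]
and call $(x,x')$ \emph{correlated} if $\Gamma(x,x')>\kappa^2/8$. Fix a small standard $\beta>0$.

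\step{Step 1. Correlation forces bounded stretch.}
Given standard $C_1,C_2$ and an unlimited $s$, cut $[0,1]$ into $\lceil C_1|s|\rceil$ equal intervals. An \emph{$s$-arc} is a copy of one of them at a fixed height $r$ under the roof. These arcs cover almost all of $X$. Call an $s$-arc \emph{linked} if on it $\phi_s[u,r]=[u+b,-\sigma(u)]$, with $b$ constant, $|\sigma'|\le C_2|s|$ and $|\sigma''|\ge s^2/C_2$. We claim that for each large $H$ there are $C_1,C_2$ such that, for all unlimited $s$,
\begin{equation}\label{e:link}
\mu\{z:(z^\circ,(\phi_sz)^\circ)\text{ is correlated and }z\text{ is not on a linked $s$-arc}\}\le\beta .
\end{equation}

For all $x,x'$, the mean of $\Gamma(x,\phi_tx')^2$ over $|t|\le C_0R$ is at most
\[
\Lambda_R(x')=\frac1{H^2}\int_0^H\!\!\int_0^H\Big|\frac1{2C_0R}\int_{-C_0R}^{C_0R}g(\phi_{t+t_1}x')g(\phi_{t+t_2}x')\,dt\Big|\,dt_1dt_2 .
\]
By the ergodic theorem and weak mixing, $\lim_{H\to\infty}\lim_{R\to\infty}\int\Lambda_R\,d\mu=0$. So, by Chebyshev's inequality and Lemma \ref{l:shear}, for large $H$ and then large $R$ the points with $\Sigma_s\ge R$ contribute at most $\beta/2$ to \eqref{e:link}.

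The points with $d_s<3/(C_1|s|)$ lie over a set of length $O(1/C_1)$, so they contribute at most $\beta/2$ if $C_1$ is large. At any other tempered point we have $Kd_s^2\le R$ and $|\sigma'(0)|d_s\le R$. Lemma \ref{l:convex} then gives $d_s\le16R/|n|\le CR/|s|$. Thus $d_s$ is of order $1/|s|$ and $K$ is of order $s^2$. By \eqref{e:curv} the arc of this point is linked, for a suitable $C_2$. This proves \eqref{e:link}.

\step{Step 2. Almost orthogonal functions.}
If $H$ is large, there is a thin compact set $G_0$ with $\lambda(G_0)>1/2$ on which $\frac1H\int_0^Ha(\phi_ty)g(\phi_tx)\,dt\ge\kappa/2$. Fix a small standard $\vartheta>0$. By compactness, each section $\{x:(y,x)\in G_0\}$ has an open neighborhood $V$ with $V\cap\phi_tV=\emptyset$ for $\vartheta\le|t|\le1$. By compactness again, there is a finite family $\mathcal F$ of continuous functions $\psi:X\to[0,1]$, each supported in such a set $V$, such that on each section one of them equals $1$.

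For $\psi\in\mathcal F$ define $F_s^\psi$ to be zero outside the linked $s$-arcs and, on each linked arc, to be $\psi\circ\phi_s$ minus its mean over that arc. By the bounds on $\sigma$, this mean is almost surely at most $C_3\vartheta^{1/2}$, where $C_3$ depends only on $C_1,C_2$.

There is a function $e(M)$, tending to $0$ as $M\to\infty$, such that for all unlimited $s$
\begin{equation}\label{e:orth}
\Big|\int F^\psi_sF^\psi_{s'}\,d\Leb\Big|\le e(M)\qquad\text{if }|s'|\ge M|s| .
\end{equation}
Indeed, $F^\psi_{s'}$ has mean zero on each $s'$-arc. The $s'$-arcs not contained in an $s$-arc have total measure $O(1/M)$. On any other $s'$-arc, the oscillation of $F_s^\psi$ is, up to $o(1)$, at most that of $\psi$ on an orbit segment of length $O(1/M)$ around $(\phi_sz)^\circ$, where $z$ is a point of the arc. Now use dominated convergence.

\step{Step 3. Counting correlated pairs.}
Given $M$ and $N$, any sufficiently large finite set of reals contains $s_1,\dots,s_N$ with
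\begin{equation}\label{e:hier}
|s_{j+1}-s_i|\ge M|s_j-s_i|\qquad(i<j<N).
\end{equation}
To see this, cut the convex hull into $2M+2$ equal parts and take a part with the most points. Let $s_N$ be the end of the hull farther from this part, and continue inside the part.

Let $G$ be the set of pairs that visit $G_0$ with lower frequency greater than $1/2$. It is invariant and has full measure. It suffices to show that, for suitable $M$ and $N$ and all separated times satisfying \eqref{e:hier}, the set
\[
E=\{z:(x_1,\dots,x_N)\in G^{(N)}\},\qquad x_j=(\phi_{s_j}z)^\circ,
\]
has measure at most $\eta$.

Let $E'$ be the set of $z$ for which there are $y\in X$ and a set $\mathcal S$ of at least $N/4$ indices with $(y,x_j)\in G_0$ for $j\in\mathcal S$. Points of $E$ visit $E'$ with lower frequency at least $1/4$, so $\mu(E)\le4\mu(E')$ by Fatou's lemma.

On $E'$, the Cauchy--Schwarz inequality gives $\sum_{i,j\in\mathcal S}\Gamma(x_i,x_j)\ge\kappa^2|\mathcal S|^2/4$. So for large $N$ at least $\kappa^2N^2/300$ pairs $i<j$ in $\mathcal S$ are correlated. Moreover, one function $\psi\in\mathcal F$ satisfies $\psi(x_j)=1$ for all $j\in\mathcal S$. Let $U(z)$ count the correlated pairs $i<j$ for which $\phi_{s_i}z$ is not on a linked $(s_j-s_i)$-arc. The other correlated pairs in $\mathcal S$ are counted by the sum of $\psi(x_j)$ over all linked pairs. Hence, almost everywhere on $E'$ and up to $o(1)$,
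\[
\frac{\kappa^2N^2}{300}\le U(z)+C_3\vartheta^{1/2}N^2+\sum_{\psi\in\mathcal F}\sum_i\Big|\sum_{j>i}F^\psi_{s_j-s_i}(\phi_{s_i}z)\Big| .
\]
Integrate this using \eqref{e:link}, \eqref{e:orth} and the bounded density of $\mu$:
\[
\frac{\kappa^2}{300}\,\mu(E')\le\beta+C_3\vartheta^{1/2}+C|\mathcal F|\big(N^{-1}+e(M)\big)^{1/2}.
\]
Choosing first $\beta$, then $\vartheta$, and finally $M$ and $N$, we make the right side as small as we wish.\qed

\begin{thebibliography}{99}
\bibitem{BU} P. Berk, C. Ulcigrai, \emph{Disjointness of rescalings of smooth area preserving flows on surfaces}, arXiv:2606.10714.
\bibitem{CW} J. Chaika, A. Wright, \emph{A smooth mixing flow on a surface with non-degenerate fixed points}, J. Amer. Math. Soc. 32 (2019), 81--117.
\bibitem{CV} Y. Colin de Verdi\`ere, J. Vey, \emph{Le lemme de Morse isochore}, Topology 18 (1979), 283--293.
\bibitem{CFS} I. P. Cornfeld, S. V. Fomin, Ya. G. Sinai, \emph{Ergodic theory}, Springer, 1982.
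\bibitem{Cut} N. Cutland, \emph{Nonstandard measure theory and its applications}, Bull. London Math. Soc. 15 (1983), 529--589.
\bibitem{JR} A. del Junco, D. Rudolph, \emph{On ergodic actions whose self-joinings are graphs}, Ergodic Theory Dynam. Systems 7 (1987), 531--557.
\bibitem{FK} B. Fayad, A. Kanigowski, \emph{Multiple mixing for a class of conservative surface flows}, Invent. Math. 203 (2016), 555--614.
\bibitem{FKZ} B. Fayad, A. Kanigowski, R. Zelada, \emph{A non-mixing Arnold flow on a surface}, Adv. Math. 465 (2025).
\bibitem{FKU} K. Fr\k{a}czek, A. Kanigowski, C. Ulcigrai, \emph{Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus}, arXiv:2505.13193.
\bibitem{FL1} K. Fr\k{a}czek, M. Lema\'nczyk, \emph{A class of special flows over irrational rotations which is disjoint from mixing flows}, Ergodic Theory Dynam. Systems 24 (2004), 1083--1095.
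\bibitem{FL2} K. Fr\k{a}czek, M. Lema\'nczyk, \emph{On mild mixing of special flows over irrational rotations under piecewise smooth functions}, Ergodic Theory Dynam. Systems 26 (2006), 719--738.
\bibitem{Fur} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977), 204--256.
\bibitem{KK} A. Kanigowski, J. Ku\l aga-Przymus, \emph{Ratner's property and mild mixing for smooth flows on surfaces}, Ergodic Theory Dynam. Systems 36 (2016), 2512--2537.
\bibitem{KKU} A. Kanigowski, J. Ku\l aga-Przymus, C. Ulcigrai, \emph{Multiple mixing and parabolic divergence in smooth area-preserving flows on higher genus surfaces}, J. Eur. Math. Soc. 21 (2019), 3797--3855.
\bibitem{KOZ} A. Kanigowski, A. Okunev, R. Zelada, \emph{Weak mixing for area preserving flows on surfaces}, arXiv:2602.15719.
\bibitem{KMS} S. Kerckhoff, H. Masur, J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986), 293--311.
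\bibitem{King} J. King, \emph{Joining-rank and the structure of finite rank mixing transformations}, J. Analyse Math. 51 (1988), 182--227.
\bibitem{Rat} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983), 277--313.
\bibitem{Rav} D. Ravotti, \emph{Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces}, Ann. Henri Poincar\'e 18 (2017), 3815--3861.
\bibitem{Rud} D. Rudolph, \emph{An example of a measure preserving map with minimal self-joinings, and applications}, J. Analyse Math. 35 (1979), 97--122.
\bibitem{RT} V. V. Ryzhikov, J.-P. Thouvenot, \emph{Disjointness, divisibility, and quasi-simplicity of measure-preserving actions}, Funct. Anal. Appl. 40 (2006), 237--240.
\bibitem{SK} Ya. G. Sinai, K. M. Khanin, \emph{Mixing for some classes of special flows over rotations of the circle}, Funct. Anal. Appl. 26 (1992), 155--169.
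\bibitem{U1} C. Ulcigrai, \emph{Mixing of asymmetric logarithmic suspension flows over interval exchange transformations}, Ergodic Theory Dynam. Systems 27 (2007), 991--1035.
\bibitem{U2} C. Ulcigrai, \emph{Weak mixing for logarithmic flows over interval exchange transformations}, J. Mod. Dyn. 3 (2009), 35--49.
\bibitem{U3} C. Ulcigrai, \emph{Absence of mixing in area-preserving flows on surfaces}, Ann. of Math. 173 (2011), 1743--1778.
\bibitem{Zhai} Y. Zhai, \emph{Special flow systems with the minimal self-joining property}, arXiv:2507.10962.
\bibitem{Zim} R. Zimmer, \emph{Ergodic actions with generalized discrete spectrum}, Illinois J. Math. 20 (1976), 555--588.
\end{thebibliography}
\end{document}
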